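# Approximating Edit Distance at the Hamming Sampling Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathtt{ED}_a$ be the edit distance in which an insertion or deletion costs $1$ and a substitution costs $1/a$. Goldenberg, Kociumaka, Krauthgamer, and Saha distinguish $\mathtt{ED}_a\le k$ from $\mathtt{ED}_a>(1+\epsilon)k$ in time $\tilde O(n/a+ak^3)$, for strings of total length $n$, any $k\ge1$, and fixed $\epsilon>0$. We improve this to
$$n^{o(1)}\cdot\min\Big\{1+\frac na,\ \frac{n}{ak}+ak^3\Big\}.$$
The term $n/(ak)$ is necessary even for Hamming distance, so the bound is optimal up to the factor $n^{o(1)}$ whenever $a^2k^4\le n$. For $a=1$, it gives a $(1+\epsilon)$-approximation of the ordinary edit distance in time $n^{o(1)}(n/k+k^3)$. Earlier sublinear-time algorithms had at least polylogarithmic approximation ratios. For all $a$ and $k$, we also show that it suffices to read $n^{o(1)}(1+n/(ak))$ characters of one of the two strings.

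## 1 Introduction

Deciding whether two strings differ in at most $K$ positions or in more than $(1+\epsilon)K$ takes about $n/K$ random comparisons. Once insertions and deletions (*indels*) are allowed, it is no longer clear which characters to compare. Does this make estimation polynomially more expensive?

Goldenberg, Kociumaka, Krauthgamer, and Saha [GKKS23] studied the transition through the distance $\mathtt{ED}_a$, which charges $1$ per indel and $1/a$ per substitution. For a threshold $k\ge1$, their main theorem gives a $(1+\epsilon)$-approximation in time $\tilde O(n/(\epsilon^3a)+ak^3)$. A budget of $k$ pays for $ak$ substitutions, so the first term is $k$ times the cost of Hamming sampling. In particular, the bound is never sublinear for $a=1$.

Most subsequent progress concerns $a=1$. Mao and Rubinstein [MR26] obtained a $(1+\epsilon)$-approximation in time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint of OpenAI [OAI26] reaches $n^{1+o(1)}$. These algorithms read the whole input, as do those for general metric weights, such as [DKK26]. In sublinear time, the best known ratio is polylogarithmic [BCFN22], and a subpolynomial ratio is attainable in time $n^{o(1)}(n/k+k^2)$ [BCFK24]. We know of no earlier sublinear-time constant-factor approximation for general strings, and of no improvement to [GKKS23] for polynomially large $a$.

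### 1.1 Our Contribution

We assume constant-time access to the input characters. The notation $\hat O(\cdot)$ hides factors $n^{O(\log\log\log n/\log\log n)}=n^{o(1)}$.

**Problem 1.1** (Approximate Bounded $\mathtt{ED}_a$ [GKKS23]). The input consists of strings $X,Y$ of total length $n$, an integer $a\ge1$, and a threshold $k$. The algorithm must accept if $\mathtt{ED}_a(X,Y)\le k$ and reject if $\mathtt{ED}_a(X,Y)>(1+\epsilon)k$.

**Theorem 1.2.** *For every fixed $\epsilon\in(0,1)$ and all $a,k\ge1$, Problem 1.1 can be solved with high probability*

1. *in time $\hat O(1+n/a)$, reading only $\hat O(1+n/(ak))$ characters of $X$; and*
2. *in time $\hat O(n/(ak)+ak^3)$.*

Part 1 removes the additive term of [GKKS23] on the whole parameter range. For $a=1$, its time bound recovers the result of [OAI26]. Part 2 keeps the additive term and divides the leading term by $k$.

If $ak\le n/5$, every algorithm must read $\Omega(n/(ak))$ characters of $X$, even if it knows $Y$. To see this, take $Y=0^{n/2}$, and let $X$ either equal $Y$ or contain $\lceil 2ak\rceil$ randomly placed ones. Hence, up to $n^{o(1)}$, the number of characters in Part 1 is always optimal, and the time in Part 2 is optimal for $a^2k^4\le n$.

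Some superpolylogarithmic overhead is unavoidable in Part 1. For $a=1$ and $k=\Theta(n)$, constant-factor approximation requires $n^{\Omega(1/\log\log n)}$ queries to $X$ [AKO10]. Our exponent matches this one up to a factor $O(\log\log\log n)$.

We do not obtain time $\hat O(n/(ak)+\mathrm{poly}(k))$ with an additive term independent of $a$. For $a=1$, we do not reach the additive term $k^2$ that [BCFK24] achieves with a larger ratio. Our result is asymptotic, with very large constants, and [GKKS23] remains preferable when $\epsilon$ or $k$ is very small.

### 1.2 Notation

Strings are indexed from $0$, and $[i..j)$ and $[i..j]$ denote integer intervals. A comparison with a position outside $Y$ counts as a mismatch. Logarithms are binary, $\ell=\lceil\log\log n\rceil$, and $\tilde O$ hides powers of $\log n$. We assume that $n$ exceeds a constant depending on $\epsilon$; smaller inputs are solved exactly. "W.h.p." means with probability $1-n^{-C}$ for any desired constant $C$. A *scale* is a number $2^j$ with $j\in\mathbb Z$, and $\|\cdot\|$ is the $\ell_1$ norm.

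### 1.3 Technical Overview

**From strings to layers.** Each character of $X$ defines a table of costs, indexed by the shifts at which an alignment enters and leaves that character. The distance is an entry of the min-plus product of these tables. Our main tool, Theorem 2.2, estimates such an entry at nearly the sampling rate needed for an ordinary sum. It works on a tree of degree $M\approx\log^{0.01}n$ and height $J=\Theta(\log n/\ell)$.

**Refinement in rounds.** We adopt the following plan from [OAI26]. Start with a coarse approximation in the style of [AKO10], and improve it in passes, each consisting of $o(J)$ rounds. Cost proxies and a telescoping variance confine the optimal path to a narrow band at most nodes; this is related to the deviation argument of [MR26]. Inside a band, an entropy-regularized learner [RS13] chooses a path from the values of earlier rounds. Calls to earlier rounds are affordable because a chain of calls contains few of them. We prove everything we need from this plan.

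In [OAI26], a node makes slightly more than $M$ calls within the current round, which leads to almost-linear work. We reduce this number to $\ell^{O(1)}$. So few samples leave an error far above the $o(1/J)$ that one level can afford. The sampling must therefore be essentially unbiased, which rules out taking minima of noisy values. Yet the analysis needs values that decrease over the rounds and are nearly Lipschitz in the shifts. Two devices provide these properties.

**Monotonicity by interlacing.** The learner's ideal value in round $t$ is an increment $\mu^t$ of a concave potential. We report its linearization at the previous round's data. This is affine in the children's current values, so it can be sampled. It also lies between $\mu^t$ and $\mu^{t-1}$, so it decreases.

**Lipschitz continuity by a random offset.** A state may adopt the estimate of a nearby state, but only after paying a random surcharge. A noisy comparison then hurts with probability proportional to the noise. The expected loss is quadratic, and its sum over the rounds is bounded by a telescoping sum.

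**Reading $Y$ sparingly.** A sampled character of $X$ is compared with $\Theta(k)$ characters of $Y$. To avoid this cost in Part 2, we cut the strings at random aperiodic windows and sample the resulting pieces, as in [BCFK24]. Within a piece we prune periodic subtrees, in the spirit of [BCFN22].

## 2 Layered Instances

Fix an integer *width* $W\ge1$. A *state* is a pair $q=(s,s')\in[-W..W]^2$ of *shifts*, and we write $z(q)=s'-s$. A *table* is a real function on states. It is *Lipschitz* if $|c(q)-c(r)|\le\|q-r\|$ for all $q,r$. The product
$$(c\otimes c')(s,s')=\min_r\,\big(c(s,r)+c'(r,s')\big)$$
preserves both this property and the inequality $c\ge|z|$. The table $|z|$ is neutral among Lipschitz tables. Put $M=2^{\lceil\ell/100\rceil}$ and $J=\lceil\log_Mn\rceil$.

**Definition 2.1.** A *layered instance* is a complete $M$-ary tree of height $J$ with a Lipschitz table $c_v\ge|z|$ at every node. An internal node with children $v_1,\dots,v_M$ satisfies $c_v=c_{v_1}\otimes\dots\otimes c_{v_M}$. Every node also has a Lipschitz table $D_v$ and a *slack* $\beta_v\in[0,2n]$, equal to zero at the leaves, such that
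$$D_v\le c_v\le D_v+\beta_v.$$
The instance is accessed only through *inspections*. Inspecting $v$ with *precision* $\beta$, a scale, reveals $\max(\beta_v,\beta)$ and gives constant-time access to $D_v$. The inspection *fails* if $\beta_v>\beta$.

The following theorem is proved in Section 4.

**Theorem 2.2.** *Let $W,w\in[1,4n]$. Given a layered instance of width $W$ and a state $q$, one can compute $E\in[0,\infty]$ such that, w.h.p., $E\ge c_{\rm root}(q)$, and $E\le c_{\rm root}(q)+O(w/\ell)$ if $c_{\rm root}(q)\le w$. Moreover:*

- *(i) For every node and every $\beta>0$, the expected number of its inspections with precision at most $\beta$ is $\hat O(\min(1,\beta/w))$.*
- *(ii) A non-root node is inspected only after a failed inspection of a proper ancestor at most $\ell$ levels higher.*
- *(iii) A run with $\varphi$ failed inspections makes $\hat O(1+\varphi)$ inspections and spends $\hat O(W(1+\varphi))$ time outside them.*

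We also use precision sampling [AKO10], in the threshold form used in [OAI26].

**Lemma 2.3.** *Given $w>0$ and $N\le n^{O(1)}$, one can draw scales $\beta_1,\dots,\beta_N\in[w/\tilde O(N),\,w]$ with $\mathbb E[1/\beta_i]=\tilde O(1/w)$, together with a function $\mathrm{Sum}$ computable in $O(N)$ time, with the following property. For any fixed $g_i,h_i\ge0$, w.h.p., every vector $e$ satisfies both implications below.*

- *If $e_i\ge g_i$ for all $i$, then $\mathrm{Sum}(e)\ge\sum_i g_i$.*
- *If $e_i\le h_i+\beta_i$ for all $i$, then $\mathrm{Sum}(e)\le(1+O(1/\log n))\sum_i h_i+w$.*

*Proof.* Let $\lambda=1/\log n$ and $\tau=\lambda w/(C\log n)$ for a large constant $C$. Draw $\tau_i$ independently and uniformly from $\{\tau/N,2\tau/N,\dots,\tau\}$, and let $\beta_i$ be the largest scale not exceeding $\lambda\tau_i$. The bound on $\mathbb E[1/\beta_i]$ is a harmonic sum.

The function $\phi_i(x)=\max(x,\tau)\cdot\mathbf 1[x\ge\tau_i]$ is nondecreasing. For $x\ge\tau$ it equals $x$. For $0\le x<\tau$, it takes values in $\{0,\tau\}$ and has mean in $[x-\tau/N,x]$. By the Chernoff bound, any fixed nonnegative vector $x$ satisfies, w.h.p.,
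$$\Big|\sum_i\phi_i(x_i)-\sum_i x_i\Big|\le\lambda\sum_i x_i+w/4.$$
If $\tau_i\le e_i\le h_i+\beta_i$, then $e_i\le h_i/(1-\lambda)$. Thus $e_i\le h_i+\beta_i$ always implies $\phi_i(e_i)\le\phi_i(h_i/(1-\lambda))$. Apply the displayed bound to $g$ and $h/(1-\lambda)$, and set $\mathrm{Sum}(e)=(\sum_i\phi_i(e_i)+w/4)/(1-\lambda)$. ∎

## 3 Approximating $\mathtt{ED}_a$

If $k\ge n$, we accept. If $k\ge n/(\epsilon a)$, it suffices to compare $\big||X|-|Y|\big|$ with $k$, as observed in [GKKS23]. We therefore assume $k\le n$ and $k=O(n/a)$, and we round $k$ up to an integer. Our goal is a value $E$ such that, w.h.p.,
$$E\ge\mathtt{ED}_a(X,Y),\qquad\text{and}\qquad E\le\mathtt{ED}_a(X,Y)+O(k/\ell)\ \text{ if }\ \mathtt{ED}_a(X,Y)\le k.\tag{1}$$
Comparing $E$ with $(1+\epsilon)$ times the original threshold then solves Problem 1.1.

Such guarantees can be *amplified*. Suppose that the lower bound holds w.h.p. on every input. Suppose also that, on the promised inputs, the upper bound and a time limit are met with constant probability. We then make $O(\log n)$ runs, let any run that exceeds the limit return $\infty$, and take the minimum.

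### 3.1 Arbitrary Thresholds

Give leaf $x\in[0..|X|)$, called a *row*, the table
$$c_x(s,s')=|s-s'|+\tfrac1a\cdot\mathbf 1\big[s\le s'\text{ and }X[x]\ne Y[x+r]\text{ for all }r\in[s..s']\big].$$
Give the remaining leaves the table $|z|$. A unit change that increases $|s-s'|$ cannot turn the indicator on, so $c_x$ is Lipschitz. Let $I_v$ be the interval of rows below $v$.

**Lemma 3.1.** *If $q_0=(0,|Y|-|X|)$ is a state, then $c_{\rm root}(q_0)\ge\mathtt{ED}_a(X,Y)$. Equality holds if $\mathtt{ED}_a(X,Y)\le W$.*

*Proof.* Pad $Y$ on the right with a fresh symbol. Let $F(x,y)=\mathtt{ED}_a(X[0..x),Y[0..y))$ for $y\ge0$, and $F(x,y)=x-y$ for $y<0$. Then $F$ is $1$-Lipschitz in $y$, and
$$F(x+1,y)\le F(x,y)+1,\qquad F(x+1,y+1)\le F(x,y)+\tfrac1a\mathbf 1[X[x]\ne Y[y]].$$
Use the first inequality when $s'<s$, and the second at the best $r\in[s..s']$ otherwise. This gives $F(x+1,x+1+s')\le F(x,x+s)+c_x(s,s')$. Summing over the rows proves the lower bound.

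Conversely, an optimal alignment cuts $Y$ into fragments $Y[x+s_x..x+1+s_{x+1})$, one per character $X[x]$, with $|s_x|\le\mathtt{ED}_a(X,Y)$. It pays at least $c_x(s_x,s_{x+1})$ for each. The case of empty $X$ is immediate. ∎

The *default* data are $D_v=c_v$ at leaves, and $D_v=|z|$ and $\beta_v=|I_v|/a$ at internal nodes. Inspecting a leaf reads at most one character of $X$ and takes $O(W)$ time, using prefix sums of the matches. Other inspections take constant time. Whenever $q_0$ is not a state, we return $\infty$.

*Proof of Theorem 1.2, Part 1.* Apply Theorem 2.2 with the default data and $W=w=k$. Lemma 3.1 gives (1). By (i), the expected number of failed inspections is
$$\sum_v\hat O\big(|I_v|/(ak)\big)=\hat O\big(n/(ak)\big).$$
By (iii), the algorithm reads $\hat O(1+n/(ak))$ characters of $X$ and takes $\hat O(k+n/a)=\hat O(n/a)$ time, both in expectation. Amplify, imposing limits on both resources. ∎

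### 3.2 Splitting the Strings into Pieces

A *window* is a fragment $X[2kj..2kj+6k)$ with $j$ an integer. It is a *break* if its shortest period exceeds $2k$. Consecutive windows overlap in $4k$ characters. By the periodicity lemma [FW65], consecutive non-breaks have the same shortest period. Hence a fragment covered by a run of non-breaks has a period of at most $2k$.

**Lemma 3.2.** *In expected time $\tilde O(1+n/(ak))$, one can either give up or find decompositions $X=X_1\cdots X_N$ and $Y=Y_1\cdots Y_N$. If $\mathtt{ED}_a(X,Y)\le k$, then with probability at least $0.8$ decompositions are found, they satisfy $\sum_j\mathtt{ED}_a(X_j,Y_j)=\mathtt{ED}_a(X,Y)$, and each $X_j$ meets $O(ak\log n)$ breaks.*

*Proof.* Sample each window with probability $1/(30ak)$. For each sampled window, test whether it is a break and find its occurrences in $Y$ at shifts in $[-k..k]$. This takes $O(k)$ time [KMP77]. A break has at most one such occurrence, since two would give it a period of at most $2k$.

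Cut $X$ at the start of each sampled break, and cut $Y$ at the start of its occurrence. Give up if an occurrence is missing or the cuts are out of order.

An optimal alignment has at most $ak$ edits, and each affects at most three windows. With probability at least $0.9$, no sampled window is affected, and then the alignment passes through all the cuts. Finally, w.h.p., any $Cak\log n$ consecutive breaks include a sampled one. ∎

We call the pairs $(X_j,Y_j)$ *pieces*. A piece is *sparse* if it satisfies the bound on breaks in Lemma 3.2.

### 3.3 Estimating the Distance of a Piece

**Lemma 3.3.** *Let $(X',Y')$ be a piece of distance $d$, and let $1\le W\le w\le4k$. In time $\hat O(|X'|/(aw)+ak^2W)$, one can compute $E$ such that, w.h.p., $E\ge d$, and $E\le d+O(w/\ell)$ if the piece is sparse and $d\le W$.*

*Proof.* We apply Theorem 2.2 to the instance of Section 3.1 for $(X',Y')$, with better data at some nodes. The coins defining these data are independent of those of Theorem 2.2. They are drawn when first needed and then kept.

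*The tables $D_v$.* Call $v$ *long* if $|I_v|\ge100aWk$, and *short* otherwise. Cut a long $I_v$, from its right end, into blocks of length $8k$. There are at least $12aW$ full blocks. For a block $b$, the set $R(b)\subseteq[-W..W]$ of shifts at which it matches $Y'$ exactly is computable in $O(k)$ time.

Let $R$ be this set for the last block. Call $v$ *periodic* if $R$ is a nonempty arithmetic progression and $O(\log n)$ random blocks all have $R(b)=R$. Other nodes keep the default data. For a periodic node, put
$$D_v(s,s')=\min_{r\in R}\big(|s-r|+|r-s'|\big)\le4W.$$
W.h.p., at least $6aW$ blocks of a periodic node have $R(b)=R$. A sequence of shifts that visits $R$ costs at least $D_v$. One that avoids $R$ pays at least $1/a$ in each of these blocks, hence at least $6W$. Thus $D_v\le c_v$.

*The slacks.* Let $h(r)$ count the rows $x\in I_v$ with $X'[x]\ne Y'[x+r]$. Then $c_v\le D_v+\max_{r\in R}h(r)/a$. Write $R=\{r_0+jp:0\le j\le j_{\max}\}$, and let $R_0$ consist of $r_0$ and all $r_0+2^ip\in R$. We claim that
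$$\max_{r\in R}h(r)\le O(\log n)\cdot\max_{r\in R_0}h(r).\tag{2}$$

Fix $r=r_0+jp\in R$. The last block has no mismatch at shift $r$. From any other row $x$, walk to $x+jp$ in steps $2^ip$, following the binary expansion of $j$. The walk stays in $I_v$, because $jp\le2W\le8k$. A step from $y$ satisfies
$$X'[y]=Y'[y+r_0+2^ip]=X'[y+2^ip]$$
unless it meets a mismatch at a shift in $R_0$. The same holds for the final equality $X'[x+jp]=Y'[x+r]$. Each of these $O(\log n)$ comparisons has a fixed offset from $x$, which proves (2).

For every scale $\beta\le|I_v|/a$, *test $\beta$* checks $\lceil C|I_v|\log^2n/(a\beta)\rceil$ random rows against all shifts in $R_0$. If this number exceeds $|I_v|$, it checks every row. Let $\beta_v$ be twice the largest $\beta$ whose test finds a mismatch, or $0$ if there is none.

By (2), w.h.p. the test for the largest scale not exceeding $\max_{r\in R}h(r)/a$ finds a mismatch. Hence $c_v\le D_v+\beta_v$. An inspection with precision $\beta$ needs only the tests for scales at least $\beta$, so it takes $\tilde O(k+|I_v|/(a\beta))$ time. The accuracy claims now follow from Theorem 2.2 and Lemma 3.1.

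*Running time.* Suppose that the piece is sparse and $d\le W$. Its *faults* are its two ends, the breaks it meets, and the edits of a fixed optimal alignment. There are $\tilde O(ak)$ faults.

Consider a long node at distance at least $20k$ from every fault. Its fragment, extended by $8k$ characters on both sides, has shortest period $p\le2k$ and is matched exactly at some shift $r^*\in[-W..W]$. Since its length-$p$ prefix is primitive, every block has $R(b)=\{r:r\equiv r^*\pmod p\}$, and none of these shifts has a mismatch in $I_v$. Thus $\beta_v=0$.

Consequently, inspections fail at only $\tilde O(ak)$ long nodes. By (ii) and $M^\ell=\hat O(1)$, only $\hat O(ak)$ long nodes are inspected. For the same reason, all inspected short nodes lie in a fixed family of $\hat O(ak)$ subtrees with $O(aWk)$ rows each. By (i), the expected number of failed inspections is
$$\hat O\big(ak+ak\cdot aWk/(aw)\big)=\hat O(ak^2).$$
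By (iii), everything except the inspections of long nodes takes expected time $\hat O(ak^2W)$. By (i), those inspections take expected time $\hat O(ak^2+|X'|/(aw))$. Amplification completes the proof. ∎

**Lemma 3.4.** *Given a piece of distance $d$ and a scale $\beta\le k$, one can compute $E$ with $E\ge d$ w.h.p. If the piece is sparse and $d\le k$, then w.h.p. $E\le(1+O(1/\ell))d+\beta$, and the time is $\hat O(1+|X'|/(a\beta)+ak^2d)$.*

*Proof.* If $|X'|=|Y'|$, let $h$ be the Hamming distance divided by $a$. In time $\tilde O(1+|X'|/(a\beta))$, sampling gives $\hat h\in[h,(1+1/\ell)h+\beta/3]$. Return $\hat h$ if $\hat h\le\max(2,\beta)$. This is correct because $\min(h,2)\le d\le h$. Otherwise $h\ge1$, so $d\ge1$. We also have $d\ge1$ if the lengths differ.

In these remaining cases, apply Lemma 3.3 for $W=1,2,4,\ldots\le4k$ with $w=\max(W,\beta)$. Return the first result $E\le w$, or $\infty$ if there is none.

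For a sparse piece with $d\le k$, the loop stops at the latest when $W\ge2d$. So it uses only widths $W\le4d$, which gives the time bound. If it stops with $W<\beta$, then $E\le\beta$. Otherwise $d\le E\le W$, and Lemma 3.3 gives $E\le d+O(W/\ell)=(1+O(1/\ell))d$. ∎

*Proof of Theorem 1.2, Part 2.* Split the strings by Lemma 3.2, returning $\infty$ if it gives up. Draw precisions $\beta_j$ by Lemma 2.3 with $w=k/\ell$. Estimate each piece by Lemma 3.4, and apply $\mathrm{Sum}$ to the estimates.

The distances $d_j$ of the pieces always sum to at least $\mathtt{ED}_a(X,Y)$, so the lower bound in (1) holds w.h.p. On the good event of Lemma 3.2, the upper bound holds too, and the pieces take total time
$$\sum_j\hat O\big(1+|X_j|/(a\beta_j)+ak^2d_j\big).$$
Here $\sum_jd_j\le k$ and $\mathbb E[1/\beta_j]=\tilde O(1/k)$. By Markov's inequality, with constant probability the run is accurate and finishes in time $\hat O(n/(ak)+ak^3)$. Amplify. ∎

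## 4 Estimating Costs in Layered Instances

This section proves Theorem 2.2. We use the parameters
$$\rho=2^{-\ell^3},\quad\gamma=\ell^{-6},\quad\eta=\ell^9,\quad\theta=\ell^{-15},\quad m=\ell^{46},$$
$$\delta=M^{-3},\quad T=\lceil\sqrt J\rceil,\quad S=\lceil J/\ell^5\rceil.$$
Every fixed power of $\ell$ is $o(M)$. Also $M^7=o(\sqrt J)$ and $2^{O(\ell^2)}\rho=o(1)$.

We add $n^{-2}$ to every leaf table and adjust each $D_v$ accordingly. This changes the root cost by at most $M/n$ and ensures $c_v\ge n^{-2}$ everywhere.

For a scale $w$, the *$w$-grid* consists of the multiples of $\max(1,\rho w)$. *Rounding* a state moves both shifts toward zero onto the grid, by at most $2\rho w$ in total. Let $Q_w$ be the set of grid states with $|z|\le w$. Then $|Q_w|=O(W/\rho)$.

We define random tables indexed by nodes and scales, each with its own coins. A table is computed only when *requested* and is then stored. Only scales between $n^{-O(1)}$ and $n^{O(1)}$ involve any randomness, so a union bound covers all the tables, requested or not.

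### 4.1 A Coarse Approximation

**Definition 4.1.** For a scale $A\ge1$, an *$A$-seed* is a family of functions $E_{v,w}\ge c_v$ on $Q_w$ such that $E_{v,w}(q)\le w/16$ whenever $c_v(q)\le w/A$. For $w<n^{-2}$ we take $E_{v,w}=\infty$.

Our first seed adapts the tree distance of [AKO10].

**Lemma 4.2.** *The procedure $\mathtt{Coarse}$ below yields, w.h.p., a $2^{O(\ell^2)}$-seed.*

*Proof.* The request $\mathtt{Coarse}(v,w)$ returns a function $H_{v,w}$ on shifts. If $\beta_v\le w$, it returns $H_{v,w}(s)=D_v(s,s)+w$.

Otherwise, let $u_1,\dots,u_N$ be the descendants $\ell$ levels below $v$, or the leaves if these are closer. Draw scales $b_1,\dots,b_N$ by Lemma 2.3, and request each $H_{u_i,b_i}$. By two sweeps, compute
$$e_i(s)=\min_r\big(H_{u_i,b_i}(r)+2|s-r|\big),$$
and return $H_{v,w}(s)=\mathrm{Sum}(e(s))$.

For nodes of height at most $j\ell$, we show by induction that, for all $s,s'$,
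$$c_v(s,s)\le H_{v,w}(s)\le K_j\,c_v(s,s')+w.$$
If $\beta_v\le w$, any $K_j\ge2$ works. Otherwise, $e_i(s)\ge c_{u_i}(s,s)$ by the Lipschitz property, which gives the lower bound. Optimal shifts $s=s_0,\dots,s_N=s'$ satisfy
$$e_i(s)\le K_{j-1}c_{u_i}(s_{i-1},s_i)+2c_v(s,s')+b_i.$$
So we can take $K_j=(1+O(1/\log n))(K_{j-1}+2M^\ell)=2^{O(\ell^2)}$. Finally, set $E_{v,w}(s,s')=H_{v,w/32}(s)+|s-s'|$. ∎

Sections 4.2–4.5 describe one *pass*. It starts from an $A$-seed with $64\le A\le2^{O(\ell^2)}$, which we regard as fixed.

### 4.2 Proxies and Straight Paths

Define the Lipschitz table
$$U_v(q)=\min\big\{w/16+\|q-r\| : w\text{ a scale},\ r\in Q_w,\ E_{v,w}(r)\le w/16\big\}.$$
A node is *marked* if $T$ divides its height. The *proxy* of $v$ is
$$P_v=\begin{cases}\min(D_v+\beta_v,\ U_v)&\text{if $v$ is marked,}\\ \min(D_v+\beta_v,\ P_{v_1}\otimes\dots\otimes P_{v_M})&\text{otherwise.}\end{cases}$$

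**Lemma 4.3.** *The proxies are Lipschitz and satisfy $c_v\le P_v\le\frac A4c_v$. A request $\mathtt{Proxy}(v,w)$ computes a function $\tilde P_{v,w}\ge P_v$ on $Q_w$, with $\tilde P_{v,w}\le P_v+\rho w$ wherever $P_v\le w$. Apart from its inspections and seed requests, it takes $\hat O(W)$ time.*

*Proof.* Since $c_v$ is Lipschitz, $U_v\ge c_v$. For the upper bound, take the scale $w\in[\frac32Ac_v(q),3Ac_v(q))$. The rounding of $q$ to the $w$-grid costs at most $w/A$. Hence $U_v(q)\le w/16+2\rho w\le\frac A4c_v(q)$. The first claim follows by induction on the height.

If $\beta_v\le\rho w$, the request returns $D_v+\rho w$. Otherwise, put $\zeta=\rho^2w/M^T$ and explore the subtree of $v$, inspecting with precision $\zeta$. Stop at marked nodes and at nodes $u$ with $\beta_u\le\zeta$. At most $2M^T$ nodes are explored. If $\beta_u\le\zeta$, then $D_u+\zeta$ overestimates $P_u$ by at most $\zeta$.

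At a marked node $u$ whose inspection fails, evaluate $U_u$ using only the seed tables with scales in $[\zeta,32w]$. Larger scales contribute only values above $2w$. A state $r$ contributed by a smaller scale has $c_u(r)\le\zeta/16$, so its rounding is contributed by the scale $A\zeta$. Thus values up to $2w$ are overestimated by $O(A\zeta)$.

Now evaluate the recursion for $P$ bottom-up, on the states with $|z|\le2w$ whose shifts are multiples of $\max(1,\zeta)$. Rounding the optimal intermediate shifts shows that each explored node adds an error of $O(A\zeta)$. The total error is $O(A\rho^2w)\le\rho w$. The time is $W(M^T/\rho)^{O(1)}=\hat O(W)$. ∎

Fix an internal node $v$, a scale $w$, and a state $q=(s,s')$. A *path* for $q$ is a sequence of shifts $s=s_0,\dots,s_M=s'$. Write
$$p_i=P_{v_i}(s_{i-1},s_i),\qquad p_{\le i}=p_1+\dots+p_i,\qquad \lambda=z(q)/P_v(q)\in[-1,1].$$
The path is *$\xi$-straight* if
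$$p_{\le M}\le P_v(q)+\xi w\qquad\text{and}\qquad|s_i-s_0-\lambda p_{\le i}|\le\xi w\quad\text{for all }i.$$

**Lemma 4.4.** *If $v$ is unmarked and $|\lambda|<1$, then any two $3\delta$-straight paths for $q$ satisfy $|s_i-s_i'|\le9\delta w/(1-|\lambda|)$ for all $i$.*

*Proof.* Let $e=|s_i-s_i'|$ with $0<i<M$. The path $s_0,\dots,s_i,s'_{i+1},\dots,s'_M$ has total proxy at most $p_{\le i}+e+p'_{\le M}-p'_{\le i}$. Since $v$ is unmarked, this total is at least $P_v(q)\ge p'_{\le M}-3\delta w$. By symmetry, $|p_{\le i}-p'_{\le i}|\le e+3\delta w$. Straightness now gives $e\le|\lambda|(e+3\delta w)+6\delta w$. ∎

### 4.3 Options and Their Raw Values

An *item* is a pair $(v,w)$ of a node and a scale. It is *terminal* if $\beta_v\le\rho w$. Every state $q\in Q_w$ with $\tilde P_{v,w}(q)\le w$ has a *wide option*. In particular, every grid state with $P_v(q)\le w/2$ has one. In a nonterminal item, such a state may also have a *narrow option*, defined below. We write $q_o$ for the state of an option $o$.

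The pass assigns to each option *values* $V^0(o),\dots,V^S(o)$, one per *round*. By induction on the height, we will show that all options $o,o'$ of the same item satisfy
$$c_v(q_o)\le V^S(o)\le\dots\le V^0(o)=2w,\tag{3}$$
$$|V^t(o)-V^t(o')|\le\|q_o-q_{o'}\|+3\theta w.\tag{4}$$
In a terminal item, set $V^t(o)=D_v(q_o)+\rho w$ for $t\ge1$. Both properties then hold.

Now fix a nonterminal item and a state $q=(s,s')$ that has a wide option. An *action* $\alpha$ chooses, for each child $v_i$, a scale $w_i\in[w/M^2,w/\rho]$ and an option $o_i$ of $(v_i,w_i)$. Writing $q_{o_i}=(r_i,r_i')$, its cost in round $t$ is
$$f^t(\alpha)=\sum_iV^t(o_i)+|s-r_1|+\sum_{i<M}|r_i'-r_{i+1}|+|r_M'-s'|.$$
By (3) for the children and the Lipschitz property, $f^t(\alpha)$ is nonincreasing in $t$ and at least $c_v(q)$. We use these costs to define *raw values* $x_o^t$.

**The wide option.** Put $x_o^0=\tilde P_{v,w}(q)$ and $x_o^t=\min(x_o^0,\min_\alpha f^{t-1}(\alpha))$.

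**The narrow option.** Among the paths for $q$ whose $M$ states lie in $Q_w$, search for one that passes the test of $2\delta$-straightness when $\tilde P_{v,w}$ and $\tilde P_{v_i,w}$ replace the proxies. The narrow option exists if such a path is found. Call the first such path the *center*, with states $\bar q_i$ and estimates $\bar p_i=\tilde P_{v_i,w}(\bar q_i)$.

Let $w_i$ be the least scale that is at least $4\bar p_i+w/M^2$. Since $\sum_i\bar p_i\le(1+2\delta)w$, we have
$$w_i\le8w\qquad\text{and}\qquad\sum_iw_i\le9w.$$
Let $B_i$ consist of all options of $(v_i,w_i)$, wide and narrow, whose states are within distance $\theta w_i$ of $\bar q_i$. This set contains an option for the rounding of $\bar q_i$, and $|B_i|\le\rho^{-2}$. The *band* is $B=B_1\times\dots\times B_M$.

For $Z\in\mathbb R^B$, define
$$\Phi(Z)=\min_\pi\Big(\langle\pi,Z\rangle-\frac1\eta\sum_iw_i\,\mathrm{Ent}(\pi_i)\Big).\tag{5}$$
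Here $\pi$ ranges over the distributions on $B$, $\pi_i$ is its marginal on $B_i$, and $\mathrm{Ent}$ is entropy in nats. Let $F^t=f^1+\dots+f^t$, with $F^0=0$, and let $\pi^t$ attain the minimum for $Z=F^{t-1}+f^{t-1}$. For $t\ge1$, put
$$G^t=\Phi(F^{t-1}+f^{t-1})-\Phi(F^{t-1}),\qquad\Delta^t=\langle\pi^t,f^{t-1}-f^t\rangle,\qquad x_o^t=G^t-\Delta^t.$$
Finally, put $x_o^0=G^1$.

**Lemma 4.5.** *Suppose that (3) and (4) hold at the children of $v$. Then every option satisfies $c_v(q_o)\le x_o^S\le\dots\le x_o^0\le19w$. Moreover,*
$$\sum_{t=1}^S\big(x_o^t-f^t(\alpha)\big)\le\begin{cases}2\sum_iw_i&\text{if $o$ is wide and $\alpha$ is any action, with scales $w_i$,}\\ O(\gamma w)&\text{if $o$ is narrow and $\alpha\in B$.}\end{cases}$$

*Proof.* For a wide option, the first claim is immediate, and the sum is at most $f^0(\alpha)-f^S(\alpha)\le2\sum_iw_i$.

For a narrow option, let $\mu^t=\Phi(F^t)-\Phi(F^{t-1})$ and $\mu^0=G^1$. The function $\Phi$ is concave, and $\Phi(Z+f)-\Phi(Z)\in[\min f,\max f]$. Hence $\mu^t\ge c_v(q)$ and $\mu^0\le(2+\theta)\sum_iw_i\le19w$.

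For $t\ge2$, the points $F^{t-2}$, $F^{t-1}$, and $F^{t-1}+f^{t-1}$ are equally spaced on a line, so $G^t\le\mu^{t-1}$. Using $\pi^t$ as a candidate for $\Phi(F^t)$ gives $\mu^t\le x_o^t$. Since $\Delta^t\ge0$, the sequences interlace:
$$\mu^t\le x_o^t\le G^t\le\mu^{t-1}.\tag{6}$$
This proves the first claim.

Next, write $\pi=\pi^t$ and $Z=F^{t-1}+f^{t-1}$. The marginals $\pi_i$ have full support, because entropy has infinite slope at zero. By first-order optimality, the objective in (5) at any $\pi'$ is at least $\Phi(Z)+\sum_i\frac{w_i}\eta\mathrm{KL}(\pi_i'\|\pi_i)$.

We have $(f^{t-1}-f^t)(\alpha)=\sum_ig_i(o_i)$, where $g_i=V^{t-1}-V^t\ge0$ on $B_i$. The variational formula for $\mathrm{KL}$ therefore gives
$$\Phi(F^t)\ge\Phi(Z)-\sum_i\frac{w_i}\eta\ln\mathbb E_{\pi_i}e^{\eta g_i/w_i}.$$
By (4), any two values of $g_i$ differ by at most $10\theta w_i$. Factor out the minimum of $g_i$, and use $\eta\theta=\gamma$ and $e^y\le1+(1+10\gamma)y$ for $y\in[0,10\gamma]$. This bounds the $i$th term by $(1+10\gamma)\mathbb E_{\pi_i}g_i$. Thus $\mu^t\ge G^t-(1+10\gamma)\Delta^t$, and (6) yields
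$$x_o^t-\mu^t\le10\gamma\Delta^t\le10\gamma(\mu^{t-1}-\mu^t).$$
These differences sum to $O(\gamma w)$. Finally,
$$\sum_{t=1}^S\mu^t=\Phi(F^S)-\Phi(0)\le F^S(\alpha)+\frac1\eta\sum_iw_i\ln|B_i|=F^S(\alpha)+O(\gamma w).\qquad∎$$

### 4.4 Sampling the Values

We now define a procedure $\mathtt{Sample}(v,w,t)$ that returns a random number in $[-2w,2w]$ for every option of the item. Each call uses fresh coins and consults only the stored tables of rounds before $t$ and of earlier passes. For a terminal item, it returns $V^t$ itself.

For a nonterminal item, we *define* $V^t$ as the average of $O(\rho^{-2}\log n)$ independent calls. By Hoeffding's inequality, w.h.p. every $V^t(o)$ is within $\rho w$ of the mean output of its sampler, given the earlier tables. Fix all stored tables so that this holds.

**Estimating the raw values.** For a wide option, $x_o^t$ is determined by earlier rounds. For a narrow option,
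$$x_o^t=b_o+\sum_i\mathbb E_{o'\sim\pi_i^t}V^t(o'),\tag{7}$$
where $b_o=O(w)$ and the marginals $\pi_i^t$ are determined by earlier rounds.

In one *trial*, independently for each child $v_i$ and each scale $w'\in[w/M^2,8w]$, call $\mathtt{Sample}(v_i,w',t)$ with probability $w'/(8w)$. All options share these calls. If $(v_i,w_i)$ was called, estimate the $i$th term of (7) by substituting the output for $V^t$ and multiplying by $8w/w_i$. Otherwise, estimate that term by zero.

Let $\hat x_o$ be the average estimate of (7) over $m$ trials. For a wide option, let $\hat x_o=x_o^t$. Within a trial, the terms are independent, bounded by $16w$ in absolute value, and of total variance $O(w^2)$. Since $m(\gamma\theta)^2=\ell^4$, Bernstein's inequality gives the last of the following bounds:
$$|\mathbb E\hat x_o-x_o^t|\le9\rho w,\qquad|\hat x_o|=O(Mw),\qquad\Pr\big[|\hat x_o-x_o^t|>\tfrac12\gamma\theta w\big]\le\rho^5.\tag{8}$$

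**Algorithm 1: $\mathtt{Sample}(v,w,t)$ for a nonterminal item.**

1. Request $\tilde P_{v,w}$. For every child and every scale in $[w/M^2,w/\rho]$, request its proxy estimate and its values for rounds before $t$.
2. Compute two independent copies $\hat x$ and $\hat x'$ of the estimates above.
3. For every option $o$, set $\bar x_o=\min(x_o^{t-1},\ \hat x_o+\frac12\gamma\theta w)$.
4. For every option $o$, set $\bar y_o=\min\{\bar x_{o'}+\|q_o-q_{o'}\| : \|q_o-q_{o'}\|\le w\}$, where $o'$ ranges over the options of the item.
5. Draw $u$ uniformly from $[0,\theta w]$. Set $\omega_o=\hat x_o'$ if $\bar x_o\le\bar y_o+u$, and $\omega_o=\bar y_o+u$ otherwise.
6. Return the numbers $\omega_o+30(S+1-t)\rho w$, clipped to $[-2w,2w]$.

**Lemma 4.6.** *Properties (3) and (4) hold for every item. Every option of a nonterminal item also satisfies*
$$\sum_{t=1}^SV^t(o)\le\sum_{t=1}^Sx_o^t+O(\gamma w).$$

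*Proof.* Assume (3) and (4) at the children, so that Lemma 4.5 applies. Let
$$y_o^t=\min_{o'}\big(x_{o'}^t+\|q_o-q_{o'}\|\big).$$
This is a Lipschitz function of $q_o$. It is at least $c_v(q_o)$, and it is at most $w$ because of the wide option at $q_o$. Hence only the $O(\rho^{-2})$ options within distance $w$ affect the minimum.

Fix $o$ and omit it from subscripts. By (8), with probability $1-O(\rho^3)$ the copy $\hat x$ is accurate to $\frac12\gamma\theta w$ on all these options. On this event,
$$x^t\le\bar x\le\min(x^{t-1},x^t+\gamma\theta w),\qquad y^t\le\bar y\le\min(y^{t-1},y^t+\gamma\theta w).$$
Let $\omega^*$ be $\omega$ with $x^t$ in place of $\hat x'$, and let $\nu^t$ be the mean of $\omega^*$ conditioned on the event. Checking the two branches of Step 5 gives
$$\min(x^t,y^t+u)\le\omega^*\le\min(\bar x,\bar y+u)\le\min(x^{t-1},y^{t-1}+u).$$
Averaging over $u$, we obtain $\nu^t\le\mathbb E_u\min(x^{t-1},y^{t-1}+u)\le\nu^{t-1}$ for $t\ge2$. We also obtain $y^t\le\nu^t\le y^t+2\theta w$.

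Furthermore, $\omega^*>x^t$ requires $x^t<\bar y+u<\bar x$. Over the choice of $u$, this has probability at most $(\bar x-x^t)/(\theta w)$. The expected excess is therefore at most $(\bar x-x^t)^2/(\theta w)$, and so
$$\nu^t\le x^t+\gamma(x^{t-1}-x^t).\tag{9}$$

It remains to relate $\nu^t$ to $V^t(o)$. The copy $\hat x'$ is independent of the branch taken, so using it in place of $x^t$ changes the mean by at most $9\rho w$. No clipping occurs when both copies are accurate. The remaining outcomes change the mean by $O(\rho^3Mw)\le\rho w$. Including the averaging error, we get
$$\big|V^t(o)-\nu^t-30(S+1-t)\rho w\big|\le11\rho w.\tag{10}$$
The added term drops by $30\rho w$ per round, so $V^t(o)$ is nonincreasing for $t\ge1$. Clipping gives $V^1(o)\le2w$. Since $S^2\rho=o(\theta)$, we also have $y^t\le V^t(o)\le y^t+3\theta w$. This proves (3) and (4). Summing (9) and (10) over $t$ proves the last claim. ∎

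### 4.5 Accuracy of a Pass

The pass outputs $E'_{v,w}(q)=\min\{V^S(o):q_o=q\}$, or $\infty$ if $q$ has no option. By (3), $E'_{v,w}\ge c_v$.

**Lemma 4.7.** *If $q_0\in Q_{w_0}$ and $c_0:=c_{v_0}(q_0)\le2w_0/A$, then $E'_{v_0,w_0}(q_0)\le c_0+O(w_0/\ell)$. In particular, $E'$ is an $(A/2)$-seed.*

*Proof.* **The comparison tree.** For the analysis, we build a tree of triples $(v,w,q)$ with $q\in Q_w$ and $P:=P_v(q)\le w/2$. Its root is $(v_0,w_0,q_0)$, which qualifies by Lemma 4.3.

A triple is *light* if $P<w/32$. It is *final* if its item is terminal, or if it is not light and $P-|z(q)|\le w/\ell$. Final triples have no children.

For any other triple, take a path attaining $c_v(q)$. Define $p_i$ and $\lambda$ as in Section 4.2, and put $p=p_{\le M}$ and $z_i=s_i-s_{i-1}$. If $v$ is unmarked, the *defect* of the triple is
$$\chi=(p-P)+\sum_i\frac{(z_i-\lambda p_i)^2}{p_i}.$$
Both parts are nonnegative. A nonfinal triple is *good* if it is unmarked, not light, and has $\chi\le\delta^2w$. Otherwise it is *bad*.

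For a bad triple, let $w_i$ be the least scale that is at least $4p_i+w/M^2$. Since $p_i\le\frac A4c_v(q)\le Aw$, we have $w_i\le w/\rho$.

For a good triple, $p\le w$, so the path is $\delta$-straight by the Cauchy–Schwarz inequality. Because $P\ge w/32$, rounding a path to the $w$-grid and estimating the proxies changes the quantities in the straightness test by $O(M\rho w)=o(\delta w)$. Hence a center exists, and it is $3\delta$-straight. We let $w_i$ be the scales of its band. The triple is not final, so $1-|\lambda|\ge2/\ell$. Lemma 4.4 gives
$$\|(s_{i-1},s_i)-\bar q_i\|\le9\ell\delta w=o(\theta w/M^2),\tag{11}$$
and consequently $|p_i-\bar p_i|=o(w/M^2)$.

In both cases,
$$\max(4p_i,\ w/M^2)\le w_i\le8p_i+3w/M^2.\tag{12}$$
The children of the triple are $(v_i,w_i,q_i)$, where $q_i$ is the rounding of $(s_{i-1},s_i)$ to the $w_i$-grid. They satisfy $P_{v_i}(q_i)\le p_i+2\rho w_i\le w_i/2$, as required.

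Assign the narrow option to each good triple and the wide option to every other triple. The options assigned to the children of a triple form an action. By (11), this action lies in the band if the triple is good.

**Total scale.** We show by induction on the depth that the scales at each depth sum to at most $9w_0$. Rounding adds at most $2\rho w$ to the cost of a triple of scale $w$. So any antichain among the depths already covered satisfies
$$\sum c_v(q)\le c_0+18\rho Jw_0,\qquad\sum P_v(q)\le\tfrac A4\sum c_v(q)\le w_0.\tag{13}$$
We also have $p\le\frac A4c_v(q)$ for every nonfinal triple. By (12), the scales at the next depth sum to at most $8w_0+27w_0/M\le9w_0$.

**Total defect.** Let $\Theta_v(q)=z(q)^2/P_v(q)+2P_v(q)$. Since $|z|\le P_v$, this function lies in $[0,3P_v]$ and is $4$-Lipschitz. Expanding the squares gives
$$\sum_i\Theta_{v_i}(s_{i-1},s_i)-\Theta_v(q)=(2-\lambda^2)(p-P)+\sum_i\frac{(z_i-\lambda p_i)^2}{p_i}\ge\chi.$$
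Therefore $\chi\le\sum_i\Theta_{v_i}(q_i)-\Theta_v(q)+8\rho\sum_iw_i$.

Sum this over the nonfinal triples in a maximal run of unmarked heights. The positive $\Theta$-terms that do not cancel belong to an antichain, so the sum is $O(w_0)$ by (13). There are $O(\sqrt J)$ runs. Hence all defects sum to $O(\sqrt J\,w_0)$.

**Bad triples.** We claim that the children of bad triples have total scale $O(Jw_0/M)$. Marked triples contribute $O(\sqrt J\,w_0)$. An unmarked triple contributes $O(w+\chi)$, by (12) and $p\le P+\chi$. It remains to sum $w$ over the unmarked bad triples, which are of two kinds.

- Those with $\chi>\delta^2w$ have total scale $O(M^6\sqrt J\,w_0)=O(Jw_0/M)$.
- A light child of a triple of scale $w$ has $p_i\le w_i/16$, so $w_i\le6w/M^2$ by (12). Including possibly the root, light triples have total scale $O(w_0+Jw_0/M)$.

This proves the claim.

**Summing the errors.** Let $\bar V=\sum_{t=1}^SV^t(o)$, where $o$ is the option assigned to a triple. By Lemmas 4.5 and 4.6, a nonfinal triple satisfies
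$$\bar V\le\sum_i\bar V_i+2S\rho\sum_iw_i+O(\gamma w)+\mathbf 1[\text{bad}]\cdot2\sum_iw_i.$$
A final triple with a terminal item has $\bar V\le S(c_v(q)+\rho w)$. Any other final triple has $P\le|z(q)|+w/\ell\le c_v(q)+32P/\ell$ and $x_o^t\le P+\rho w$. Thus
$$\bar V\le S\big(c_v(q)+32P/\ell+\rho w\big)+O(\gamma w).$$
Add these inequalities over the tree, and apply (13) to the final triples. Since the values are nonincreasing, the option at the root satisfies
$$V^S(o)\le\frac{\bar V}S\le c_0+O\Big(\frac1\ell+\rho J+\frac{\gamma J}S+\frac J{MS}\Big)w_0=c_0+O(w_0/\ell).$$
As $c_0\le2w_0/A\le w_0/32$, this is at most $w_0/16$. ∎

### 4.6 Proof of Theorem 2.2

**Accuracy.** Start from Lemma 4.2 and make $O(\ell^2)$ passes to obtain a $64$-seed. Make one more pass, with output $E'$. Let $w^*$ be the scale in $[64w,128w)$, and round $q$ to a state $r$ on the $w^*$-grid. Return $E'_{{\rm root},w^*}(r)+2\rho w^*$, or $\infty$ if $r\notin Q_{w^*}$. This is at least $c_{\rm root}(q)$, and Lemma 4.7 gives the upper bound.

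**Local work.** Every request or sampler call begins by inspecting its node, and it makes further calls only if that inspection fails. It makes $\hat O(1)$ calls and inspections directly. It reaches a lower node only from a failed inspection at most $\ell$ levels above that node. This proves (ii) and the first half of (iii).

For the wide option, only actions of cost at most $w$ matter, and their shifts stay within distance $w$ of $s$. Hence each state has $2^{O(M\ell^3)}=\hat O(1)$ relevant actions and candidate centers, which we enumerate.

Problem (5) is a convex program in $\hat O(1)$ variables, and it is strongly convex in the marginals. Its value and optimal marginals can thus be approximated to within $\rho^3w$ and $\rho^3$, respectively, in $\hat O(1)$ time. They are used only inside Algorithm 1. These errors, and rounding to $O(\log n)$ bits, move the bounds in Lemma 4.6 by less than $\rho w$, for which (10) leaves room. Each call therefore takes $\hat O(W)$ local time, proving (iii).

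**Counting the inspections.** Give a call at scale $w'$ the weight $1/w'$. Fix a node, and consider the chains of calls along the tree path to it. Apart from stopping at successful inspections, a call chooses its subcalls using only its own coins, and no call recurs on a chain. Expected weights therefore multiply along a chain. The steps are of four kinds.

| Step | Factor in expected total weight | Occurrences in a chain |
|---|---|---|
| From a sampler to a child's sampler in the same round | $O(m\log M)=\ell^{O(1)}$ | at most $J$ |
| From a sampler, through a stored table, to samplers of an earlier round | $2^{O(\ell^3)}$ | $O(S\ell^2)$ |
| Through $\mathtt{Proxy}$ to the previous seed | $2^{O(T\ell+\ell^3)}$ | $O(\ell^2)$ |
| From $\mathtt{Coarse}$ to $\mathtt{Coarse}$ | $2^{O(\ell)}$ | $O(J/\ell)$ |

For the first row, a trial at scale $w'$ calls scale $w''$ with probability $w''/(8w')$, and there are $O(\log M)$ such scales. The next two rows follow by multiplying the number of subcalls by the largest decrease in scale. The last row is Lemma 2.3.

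A chain has $O(J)$ steps, so there are $2^{O(J)}$ sequences of kinds. Since $S\ell^5=O(J)$ and $T\ell^3=o(J)$, the expected total weight of the calls at the fixed node is at most
$$2^{O(J\log\ell)}/w=\hat O(1/w).$$
A call at scale $w'$ inspects only nodes in its own subtree, with precisions between $\rho^2w'/M^T$ and $w'$. Summing over the ancestors of the fixed node shows that it has $\hat O(\beta/w)$ inspections with precision at most $\beta$, in expectation.

Finally, a step of the first kind increases the scale by a factor of at most $8$. Steps of the next two kinds increase it by $O(1/\rho)$, and the last kind does not increase it. All precisions are therefore $\hat O(w)$, so each node has $\hat O(1)$ inspections in expectation. This proves (i). ∎

## References

- **[AKO10]** A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
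- **[BCFK24]** K. Bringmann, A. Cassis, N. Fischer, T. Kociumaka. Faster sublinear-time edit distance. SODA 2024. arXiv:2312.01759.
- **[BCFN22]** K. Bringmann, A. Cassis, N. Fischer, V. Nakos. Almost-optimal sublinear-time edit distance in the low distance regime. STOC 2022. arXiv:2202.08066.
- **[DKK26]** D. Das, E. Kipouridis, T. Kociumaka. Metric weighted edit distance: $(3+\varepsilon)$-approximation in $\tilde O_\varepsilon(N^{1.6})$ time. arXiv:2609.20796, 2026.
- **[FW65]** N. J. Fine, H. S. Wilf. Uniqueness theorems for periodic functions. Proceedings of the AMS 16, 1965.
- **[GKKS23]** E. Goldenberg, T. Kociumaka, R. Krauthgamer, B. Saha. An algorithmic bridge between Hamming and Levenshtein distances. ITCS 2023. arXiv:2211.12496.
- **[KMP77]** D. E. Knuth, J. H. Morris, V. R. Pratt. Fast pattern matching in strings. SIAM Journal on Computing 6, 1977.
- **[MR26]** X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
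- **[OAI26]** OpenAI. An almost-linear approximation scheme for edit distance. Preprint, September 2026. github.com/openai/math.
- **[RS13]** A. Rakhlin, K. Sridharan. Online learning with predictable sequences. COLT 2013.
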